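\documentclass[a4paper,11pt]{amsart}
\title{S-duality for surfaces with weighted homogeneous singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{abstract}
Consider a weighted homogeneous isolated surface singularity in $\C^3$ whose link is a rational homology sphere. Apart from one explicit family, we prove that the Euler characteristics of its Hilbert schemes of points are the Fourier coefficients of a weakly holomorphic modular form of weight $-1/2$. The leading exponent is $-(\mu+1)/24$, where $\mu$ is the Milnor number. This extends the modularity theorems for rational double points to singularities of arbitrarily large multiplicity and geometric genus. A sequence of toric flops turns the surface into a cyclic cover inside a conic bundle, where the count is a finite sum of products of theta functions.
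\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
We work over $\C$. For a smooth quasi-projective surface $S$, G\"ottsche's formula~\cite{Got} reads
\begin{align}\label{got}
\sum_{m\ge0}\chi(\Hilb^m(S))\,q^{m-\chi(S)/24}=\eta(q)^{-\chi(S)} .
\end{align}
This is the simplest instance of S-duality. On a Calabi--Yau 3-fold, S-duality predicts modularity for counts of two dimensional sheaves~\cite{GSY}. The supports of such sheaves have hypersurface singularities. This led Toda~\cite{Tod1} to expect that the series in (\ref{got}) stays modular when $S$ is singular.

Toda proved this for singularities of type $A$; see also~\cite{DS}. Gyenge, N\'emethi and Szendr\H{o}i~\cite{GNS} treated type $D$ and conjectured a formula for type $E$, which Nakajima~\cite{Nak} proved. Quot schemes on the corresponding orbifolds are studied in~\cite{BGS}. The recent work of Sheshmani~\cite{She} on hyperplane sections of a general quintic also involves only rational double points. For the cyclic quotients of type $(p,1)$, which are not hypersurfaces when $p>2$, see~\cite{Gye}.

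The arguments for types $D$ and $E$ rest on the presentation $\C^2/G$. Every other normal hypersurface singularity is non-rational, so it has no such presentation, and its Milnor lattice is not definite. We show that modularity nevertheless holds far beyond rational double points.

\subsection{Main result}
We call a $q$-series \emph{modular of weight $k\in\frac12\Z$} if it is $\eta^{2k}$ times a modular function for a congruence subgroup that is holomorphic on the upper half plane.

Let $f\in\C[x,y,z]$ be weighted homogeneous, with positive weights and an isolated singularity at the origin. Put $S_f=(f=0)$. We call $f$ \emph{exceptional} if it is a quadratic form in $x^a,y^b,z^c$ for some pairwise coprime $a,b,c\ge2$.

\begin{thm}\label{main}
Suppose that the link of $S_f$ is a rational homology sphere and that $f$ is not exceptional. Let $\mu$ be the Milnor number. Then
\[
\sum_{m\ge0}\chi(\Hilb^m(S_f))\,q^{m-(\mu+1)/24}
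\]
is modular of weight $-1/2$. The same holds for $\sum_m\chi(\Quot^m(E))q^{m+h(E)}$, where $E$ is any rank one reflexive sheaf on $S_f$ and $h(E)\in\Q$ is given by (\ref{h}) below.
\end{thm}

An exceptional $f$ has multiplicity at least $4$ and $\mu\ge135$; the first one is $x^4+y^6+z^{10}$. So the theorem covers the rational double points and the weighted homogeneous members of Arnold's fourteen families $E_{12},\dots,U_{12}$. It also covers all chains $x^a+xy^b+yz^c$ and all loops $x^ay+y^bz+z^cx$ whose link is a rational homology sphere. We make no claim about exceptional $f$, about links with $b_1>0$, or about singularities that are not weighted homogeneous.

\begin{cor}\label{cor}
Let $S$ be a quasi-projective surface whose singular points are analytically isomorphic to singularities as in Theorem~\ref{main}, with Milnor numbers $\mu_1,\dots,\mu_l$. Then
\[
\sum_{m\ge0}\chi(\Hilb^m(S))\,q^{m-(\chi(S)+\mu_1+\dots+\mu_l)/24}
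\]
is modular of weight $-\chi(S)/2$.
\end{cor}

\subsection{Outline of the proof}
The hypothesis on the link says that the Newton polygon of $f$ has no interior lattice point. If $f$ is not exceptional, we can arrange that it has lattice width one. Then $S_f$ is birationally a cyclic cover of a symplectic surface, and the Galois group lies in the group $\C^*$ defining the grading. By localization, we only have to count cyclic chains of rank one sheaves on a smooth surface.

In Section~\ref{sec:models} we attach a generating series to a surface in a Calabi--Yau 3-fold with a $\C^*$-action. We show that toric flops preserve its modularity, and so does the removal of certain chains of curves. In Section~\ref{sec:conic} we compute the series for a cyclic cover in a conic bundle. In Section~\ref{sec:proof} we connect $S_f\subset\C^3$ to such a cover. The appendix contains the product formula for cyclic chains of ideals.

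The use of flops to compute Hilbert schemes is due to Maulik~\cite{Mau} for curves and to Toda~\cite{Tod1} for surfaces. Our flop formula is a framed, equivariant version of the one in~\cite{Tod2}. We prove it directly, using the non-commutative resolutions of~\cite{VdB}, the chambers of~\cite{NN,Nag}, and an exchange argument modelled on~\cite{DWZ}. The appendix follows Borodin's treatment of cylindric partitions~\cite{Bor}, with ideals in place of partitions.

\section{Rank one sheaves on surfaces in Calabi--Yau 3-folds}\label{sec:models}

Put $\Phi_m(x)=1+x+\dots+x^m$ and $\Phi_\infty(x)=(1-x)^{-1}$, and let $B(x)=\{x\}^2-\{x\}+\frac16$. We use two classical facts. First, the theta series of a rational coset of a positive definite rational lattice of rank $r$, twisted by a character of finite order, is modular of weight $r/2$. Second, for $x\in\Q\setminus\Z$ and a root of unity $\xi$, the Siegel function
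\[
q^{B(x)/2}\prod_{y\in x+\Z}(1-\xi^{\sgn y}q^{|y|})
\]
is a \emph{modular unit}: it and its inverse are modular of weight $0$~\cite{KL}. Factoring $\Phi_m$, we see that for finite $m$ the product
\begin{align}\label{siegel}
q^{mB(x)/2}\prod_{y\in x+\Z}\Phi_m(\xi^{\sgn y}q^{|y|})
\end{align}
is also a modular unit.

\subsection{Models and their generating series}
Let $T=\C^*$.

\begin{defi}
A \emph{model} is a pair $(X,S)$ with the following properties.
\begin{itemize}
\item $X$ is a smooth quasi-projective 3-fold with a $T$-action and a nowhere vanishing 3-form of weight $\kappa>0$.
\item $S\subset X$ is a closed invariant integral surface. It is equivariantly projective and birational over an affine surface with positively graded coordinate ring. We write $\Gamma$ for the fiber over the vertex.
\item $S\setminus\Gamma$ is smooth, and its orbit space is $\mathbb P^1$.
\end{itemize}
\end{defi}

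The surface $S$ need not be normal along $\Gamma$. A \emph{framing} is an invariant divisor on $S\setminus\Gamma$. Fix one. Let $\mathcal M$ be the set of $T$-invariant coherent subsheaves $F\subset\C(S)$ whose restriction to $S\setminus\Gamma$ is the sheaf of this divisor. Let $D(F)$ be the cycle on $\Gamma$ whose multiplicities are the lengths of $F$ relative to $\mathcal O_S$ at the generic points of the curves in $\Gamma$.

The fixed locus $S^T$ is compact, so equivariant classes supported on $S$ can be integrated by localization. For a linearized $L\in\Pic(X)_\Q$ write
\[
\int\ch(F)\,e^{L}\td(X)=\psi_0\varepsilon^{-2}+\psi_1\varepsilon^{-1}+\psi_2+\cdots,
\]
where $\varepsilon$ is the equivariant parameter. For integral $L$, this is the expansion of $\sum_{i,k}(-1)^i\dim H^i(F\otimes L)_k\,e^{-k\varepsilon}$. In all other integrals we put $\varepsilon=1$. Thus $c_1(X)=\kappa$ and $\psi_0=\int_S1>0$. We define
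\begin{align}\label{h}
h_L(F)=-\psi_2+\frac{\psi_1^2}{2\psi_0}+\frac1{24}\int_S\bigl(c_2(X)-\kappa^2+\kappa S\bigr).
\end{align}
This does not depend on the linearization. The number $\psi_1$ is the same for all $F\in\mathcal M$, and we call $L$ \emph{balanced} if $\psi_1=0$. For $F,F'\in\mathcal M$ we have
\begin{align}\label{diff}
h_L(F)-h_L(F')=\chi\bigl(([F']-[F])\otimes L\bigr).
\end{align}
This is an affine function of $L$, with linear part $L\cdot(D(F')-D(F))$.

Let $X=\C^3$ have weights $w_i$, and let $S$ have degree $d$. The character of $\mathcal O_S$ is $(1-e^{-d\varepsilon})/\prod(1-e^{-w_i\varepsilon})$, which gives
\begin{align}\label{mu}
h(\mathcal O_S)=-\frac1{24}\Bigl(1+\prod_i\bigl(d/w_i-1\bigr)\Bigr)=-\frac{\mu+1}{24}.
\end{align}

\begin{lem}\label{bounded}
For each $L$ and $c$, the sheaves $F\in\mathcal M$ with $h_L(F)\le c$ are parametrized by a scheme of finite type.
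\end{lem}
\begin{proof}
Let $L'$ be a line bundle. Since $F$ is pure of dimension two, $H^0(F\otimes L')$ has finite codimension in $R_{L'}=H^0(S\setminus\Gamma,F\otimes L')$. The module $R_{L'}$ is independent of $F$, so $h_{L'}$ is bounded below on $\mathcal M$. Apply this to the vertices of a simplex with $L$ in its interior. It follows that only finitely many affine functions (\ref{diff}) occur among sheaves with $h_L\le c$.

Extend all these sheaves in the same way to a projective closure of $S$. The extensions are stable, being torsion free of rank one, and they have finitely many Hilbert polynomials. So they are bounded~\cite[Theorem~3.3.7]{HL}. Hence, for a suitable $L'$, all $F\otimes L'$ lie in the coherent sheaf generated by $R_{L'}$. They correspond to closed subsets of finitely many Quot schemes of that sheaf.
\end{proof}

For a finite order character $\zeta$ of the group of cycles on $\Gamma$, put
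\[
Z(S,L,\zeta)=\int_{\mathcal M}\zeta(D(F))\,q^{h_L(F)}\,d\chi .
\]
We say that $(X,S,L)$ is \emph{modular} if this series is modular of weight $-1/2$ for every framing and every $\zeta$.

\subsection{Wall-crossing}\label{sub:wall}
Let $O$ be the coordinate ring of a smooth affine surface. Let $g_1,\dots,g_N\in O$ define smooth curves which pass through a point $o$ and meet nowhere else. Write $m_{ij}$ for their intersection numbers. We assume:
\begin{itemize}
\item[$(*)$] If $m_{ij}>1$, then $g_i-g_j=\pm y^{m_{ij}}$ for some $y$ such that $(g_i,y)$ is the ideal of $o$.
\end{itemize}

Let $A$ be a module of finite length over $O/(g_i,g_j)\cong\C[y]/y^{m_{ij}}$. Write $\Phi(A;x)$ for the generating polynomial of the Euler characteristics of its varieties of submodules. Scaling the Jordan blocks independently gives $\Phi(A;x)=\prod\Phi_k(x)$, where $k$ runs over their sizes. In particular, grading by length or by colength gives the same polynomial.

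\begin{lem}\label{exchange}
Let $K$ be a field over $O$ in which $g_i$, $g_j$ and the element $y$ of $(*)$ are non-zero. Let $J\subset J'\subset K$ be $O$-modules with $g_ig_jJ'\subset J$. Put
\[
A=\frac{g_j^{-1}J\cap J'}{J+g_iJ'},\qquad A'=\frac{g_i^{-1}J\cap J'}{J+g_jJ'} .
\]
If both have finite length and $\length A-\length A'=m_{ij}\rho$, then
\[
\Phi(A;x)=\Phi_{m_{ij}}(x)^\rho\,\Phi(A';x).
\]
\end{lem}
\begin{proof}
This is clear if $m=m_{ij}$ equals $1$. Otherwise let $I,I'$ be the two numerators, and let $G$ be the cokernel of
\[
I\oplus I'\to J\oplus J',\qquad (v,v')\mapsto(g_jv+g_iv',\,v+v').
\]
Dividing first by $I'$ gives $G\cong(J+g_iJ')/y^mI$. Dividing first by $I$ gives $G\cong(J+g_jJ')/y^mI'$. So $A$ and $A'$ are the cokernels of embeddings of $G$ into $I/y^mI$ and $I'/y^mI'$. These two modules are flat over $\C[y]/y^m$, hence free and injective. By Schanuel's lemma, $A$ and $A'$ have the same Jordan blocks of size less than $m$. The lengths determine the remaining blocks.
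\end{proof}

Let $\overline X=(st=g_1\cdots g_N)$. It has the small resolution
\begin{align}\label{small}
X=\Bigl(\{a_ib_i=g_i\ \text{for all } i\}\setminus\bigcup_{i<j}\{a_i=b_j=0\}\Bigr)\Big/(\C^*)^{N-1},
\end{align}
where $t=\prod a_i$ and $s=\prod b_i$. Put $D_i=(a_i=0)$, $D_i'=(b_i=0)$ and $\mathcal O(l)=\mathcal O(\sum l_iD_i)$ for $l\in\Z^N$. For $i<j$, the intersection $D_i\cap D'_j$ is empty, while $D_i'\cap D_j$ is a compact curve on which $\mathcal O(l)$ has degree $m_{ij}(l_i-l_j)$.

Let $S\subset X$ be an integral surface on which the $g_i$ and the elements $y$ are non-zero. Define $\rho_{ij}$ by $S\cdot(D_i'\cap D_j)=m_{ij}\rho_{ij}$. Fix a non-zero coherent $F_0\subset\C(S)$, and a finite set $\Xi\subset\overline X$ containing the point $s=t=0$ over $o$. Let $\mathcal F$ be the set of coherent $F\subset\C(S)$ which agree with $F_0$ away from $\Xi$. Each of them gives an affine function $\gamma_F(l)=\chi([F_0(l)]-[F(l)])$ on $\R^N$.

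Call $\lambda\in\R^N$ \emph{generic} if no $\lambda_i-\lambda_j$ with $i\ne j$ is an integer. Put $\one=(1,\dots,1)$. The points $\lfloor\lambda+\theta\one\rfloor$ for $\theta\in\R$ form a lattice path $V(\lambda)$. Modulo $\one$, they are the vertices of the alcove containing $\lambda$. A \emph{$\lambda$-chain} is a family of $O$-modules $I_l\subset\C(S)$, $l\in V(\lambda)$, such that
\[
I_l\subset I_{l+e_i}\subset g_i^{-1}I_l \ \text{ for each step of the path},\qquad I_{l+\one}=t^{-1}I_l .
\]
These conditions make $I_l$ an $\mathcal O_{\overline X}$-module. We also require it to be coherent and to agree with $H^0(F_0(l))$ away from $\Xi$. The virtual colengths of $I_l$ in $R\Gamma(F_0(l))$ are the values of a unique affine function $\gamma_I$. Each of them is bounded below. So only finitely many $\gamma_I$ occur when $\gamma_I(\lambda)$ is bounded above.

\begin{prop}\label{wall}
Treat $q^\gamma$ as a formal monomial for each affine function $\gamma(x)$. Then
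\[
\int_{\lambda\text{-chains}}q^{\gamma_I}d\chi=\int_{\mathcal F}q^{\gamma_F}d\chi\cdot\prod_{i<j}\ \prod_{k>\lambda_i-\lambda_j}\Phi_{m_{ij}}(q^{k-x_i+x_j})^{\rho_{ij}} .
\]
\end{prop}
\begin{proof}
Move $\lambda$ to infinity in an integral direction $v$ with $v_1>\dots>v_N$. After perturbing $\lambda$, we cross one wall at a time.

\emph{One wall.} At the wall $\alpha:=k-x_i+x_j=0$, the path $l,\,l+e_j,\,l+e_i+e_j$ is replaced by $l,\,l+e_i,\,l+e_i+e_j$. Fix the modules at all common vertices, and put $J=I_l$ and $J'=I_{l+e_i+e_j}$. The choices of the old and of the new middle term are the submodules of $A$ and of $A'$ in Lemma~\ref{exchange}. We have exact sequences
\begin{gather*}
0\to g_j^{-1}J\cap J'\to J\oplus J'\to J+g_jJ'\to0,\\
0\to g_i^{-1}J\cap J'\to J\oplus J'\to J+g_iJ'\to0 .
\end{gather*}
Compare them with the Koszul complexes of $(a_i,b_j)$ and of $(b_i,a_j)$ on $F_0$. The first Koszul complex is exact. Hence the chain with the largest old middle term and the chain with the smallest new one have the same function $\gamma$. We call these two chains \emph{extremal}. The second Koszul complex has Euler characteristic $m_{ij}\rho_{ij}$, so $\length A-\length A'=m_{ij}\rho_{ij}$. Shrinking the old term, or enlarging the new one, by length one adds $\alpha$ to $\gamma$. By Lemma~\ref{exchange}, the old series equals the new one times $\Phi_{m_{ij}}(q^\alpha)^{\rho_{ij}}$.

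\emph{Stabilization.} Keep the notation $\lambda$ for the starting point. The values $\alpha(\lambda)$ are positive and tend to infinity. By the previous step, $\gamma_I(\lambda)$ has a lower bound $c$ that holds in all later alcoves. Fix $\gamma$. Once $\alpha(\lambda)>\gamma(\lambda)-c$, every chain with function $\gamma$ on either side of the wall is extremal. So, from some path $V_0$ on, the sets of chains with function $\gamma$ are identified with each other. The new term is always $J+g_jJ'$.

\emph{The limit.} Given such a chain on $V_0$, put
\[
J_{l'}=\sum_{l^0\in V_0}\ \prod_h g_h^{\max(l^0_h-l'_h,\,0)}\,I_{l^0}\qquad(l'\in\Z^N).
\]
Then $J_l=I_l$ on $V_0$. Let $l'=l+e_i$ be a later new vertex. Every $l^0\in V_0$ satisfies $l'_i-l'_j>l^0_i-l^0_j$, so $l_i'>l_i^0$ or $l'_j<l^0_j$. Therefore $J_{l'}=J_l+g_jJ_{l'+e_j}$. By induction, $I_l=J_l$ at all later vertices.

Let $F$ be the image of $\bigoplus I_{l^0}\otimes\mathcal O(-l^0)$ in $\C(S)$. By Serre vanishing, $R\Gamma(F(l))=J_l$ for $l$ far along the ray, and so $\gamma_F=\gamma$. Conversely, let $F\in\mathcal F$. Far along the ray, the modules $H^0(F(l))$ form chains which have function $\gamma_F$ and generate $F$. This gives a constructible bijection between the stable set of chains and $\{F:\gamma_F=\gamma\}$.
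\end{proof}

\subsection{3-fold flops}
\begin{prop}\label{flop}
Let $(X^\pm,S^\pm)$ be models in which $X^\pm$ is toric, $T$ is a subtorus, and $S^\pm$ meets the open orbit. Suppose that they are related by the toric flop of a $(-1,-1)$-curve $C\subset X^+$, and that $\lambda=L\cdot C\notin\Z$. Then $(X^+,S^+,L)$ is modular if and only if $(X^-,S^-,L)$ is.
\end{prop}
\begin{proof}
Put $\rho=S^+\cdot C$. Near the flopping curves, $X^\pm$ are the varieties (\ref{small}) for the two orderings of $N=2$ transverse lines. Fix an invariant sheaf on the complement of these curves, with invariant extensions $F_0^\pm$. The two sides have the same chains. A chain $I$ therefore has two exponents $h^\pm(I)=h_L(F_0^\pm)+\gamma_I^\pm(\lambda)$, and we compare them.

By localization, $\int_{X^+}-\int_{X^-}$ vanishes on products of at most two divisor classes. It takes the value $\rho\lambda^2$ on $SL^2$ and $-2\rho$ on $Sc_2$. Hence $\psi_0$ and $\psi_1$ agree on the two sides. For integral $L$, the difference $\psi_2^+-\psi_2^-$ is the relative length of $R\Gamma(F_0^+\otimes L)$ and $R\Gamma(F_0^-\otimes L)$. So it is a polynomial in $\lambda$, with leading term $\rho\lambda^2/2$. Its linear interpolation between consecutive integers is $\gamma_I^+-\gamma_I^-$. Thus
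\[
h^-(I)-h^+(I)=\frac\rho2\{\lambda\}(\{\lambda\}-1)+\frac\rho{12}=\frac\rho2B(\lambda).
\]
Apply Proposition~\ref{wall} on both sides and pass to $T$-fixed points. For the sheaves with the given restriction we obtain
\begin{align}\label{flopformula}
\int q^{h_L(F^-)}d\chi=\Bigl(q^{B(\lambda)/2}\prod_{y\in\lambda+\Z}(1+q^{|y|})\Bigr)^{\rho}\int q^{h_L(F^+)}d\chi .
\end{align}

Having the same restriction is a constructible equivalence relation on the bounded families of Lemma~\ref{bounded}. So we may integrate (\ref{flopformula}) over all restrictions. In doing so we may insert any character of the part of $D(F)$ away from the flopping curves. The identity holds for all $L$ in an open set. Hence we may also insert a root of unity $\xi$ raised to the power $L_1\cdot D(F)$, where $L_1\cdot C=1$. Every finite order character of $D(F)$ on either side arises in this way. Up to a constant, the factor in (\ref{flopformula}) then becomes a power of the modular unit (\ref{siegel}) with $m=1$.
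\end{proof}

\subsection{Cores}
We call $v\in S^T$ \emph{hyperbolic} in two cases. In the first, $S$ is smooth at $v$ with tangent weights of opposite signs. In the second, $S$ is given by $xy=z^k$ in homogeneous local coordinates, and $x,y$ have weights of opposite signs. In the smooth case we put $k=1$.

Use only the contribution of $v$ in (\ref{h}). Then $\psi_0<0$. From (\ref{mu}) and the character of $\C[y,z]/z^j$, the reflexive module $E_j=(x,z^j)$ with $0\le j<k$ has
\[
h(E_j)=\frac{j(k-j)}{2k}-\frac k{24}.
\]
Put $Z_j=\sum_m\chi(\Quot^m(E_j))q^{m+h(E_j)}$, with $j$ read modulo $k$. Toda's formula~\cite[\S1.3]{Tod1} states that
\begin{align}\label{toda}
\sum_{j\in\Z}Z_j\,q^{(j+k/2)^2/2k}w^j=q^{k/12}\prod_{m>0}\Phi_k(q^mw)\prod_{m\ge0}\Phi_k(q^mw^{-1}).
\end{align}
By the Jacobi triple product, $\eta^kZ_j$ is a theta series of rank $k-1$. So each $Z_j$ is modular of weight $-1/2$. The right side of (\ref{toda}) never vanishes identically in $w$, so the $Z_j$ have no common zero.

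\begin{defi}
An invariant open subset $U\subset X$ is a \emph{core} if $S\cap U$ is non-empty and closed under limits as $t\to0$, and every point of $S^T\setminus U$ is hyperbolic.
\end{defi}

For $v\in S^T\setminus U$, let $\Gamma_v$ be the closure of the orbit that tends to $v$ as $t\to\infty$. The $\Gamma_v$ are exactly the curves of $\Gamma$ not contained in $U$. They form chains. The first curve of each chain meets $U$, and the last is followed by a non-compact orbit disjoint from $U$.

We define framings, generating series and modularity for $(U,S\cap U,L)$ as before. The role of $\Gamma$ is played by the union $\Gamma_U$ of the fixed points and the complete curves in $S\cap U$.

\begin{prop}\label{core}
Let $U$ be a core. Then $(X,S,L)$ is modular if and only if $(U,S\cap U,L)$ is.
\end{prop}
\begin{proof}
Take $L$ balanced on $S$. Let $k_v$ be the multiplicity of $\Gamma_v$ in $D(F)$. Given $\mathbf k=(k_v)$, the sheaf $F$ is chosen independently on $U$ and at each $v$. Hence
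\begin{align}\label{tail}
Z(S,L,\zeta)=\sum_{\mathbf k}\zeta(\mathbf k)\,q^{Q(\mathbf k)}\,Z_U(\mathbf k)\prod_vZ_v(\mathbf k).
\end{align}
Here $Z_U(\mathbf k)$ is the series of the core for the induced framing, and $Z_v(\mathbf k)$ is one of the series $Z_j$ above. In terms of the local contributions to $\psi_0$ and $\psi_1$,
\[
Q=\sum_v\frac{\psi_{1,v}^2}{2|\psi_{0,v}|}-\frac{(\sum_v\psi_{1,v})^2}{2\psi_{0,U}} .
\]
The affine map $\mathbf k\mapsto(\psi_{1,v})$ is triangular along each chain, and invertible over $\Q$. Since $\psi_0>0$, we have $\psi_{0,U}>\sum|\psi_{0,v}|$. By the Cauchy--Schwarz inequality, $Q$ is a positive definite quadratic form in $\mathbf k-\mathbf k^0$ for some rational $\mathbf k^0$.

We claim that $Z_U(\mathbf k)$ is periodic in $\mathbf k$. The invariant rational map $S\dashrightarrow\mathbb P^1$ is regular at hyperbolic points, so it is constant on each chain. Therefore it maps the orbits of $(S\cap U)\setminus\Gamma_U$ bijectively to $\mathbb P^1$. So the framings of $U$, modulo divisors of invariant functions, form a group of rank one. The divisor on $S\cap U$ of a homogeneous function of weight $w\ne0$ has integral $w\psi_{0,U}\ne0$, whereas complete curves have integral zero. So a multiple of any framing is the divisor of a homogeneous function. Multiplication by this function preserves $h_L$ and changes $\zeta(D(F))$ by a fixed root of unity. This proves the claim.

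If the core is modular, then (\ref{tail}) is now a finite sum of products of modular forms, of total weight $-1/2$.

Conversely, suppose that $(X,S,L)$ is modular. Average (\ref{tail}) over the characters of $\mathbf k$ modulo a sufficiently divisible $r$. We find that
\[
Z_U(\mathbf k)\cdot\prod_vZ_v(\mathbf k)\cdot\sum_{\mathbf k'\equiv\mathbf k\ (r)}q^{Q(\mathbf k')}
\]
is modular of weight $-1/2$. So $Z_U(\mathbf k)$ is a meromorphic modular form of weight $-1/2$. To see that it has no poles, fix a framing of $U$ and a point $\tau$ of the upper half plane. In each chain, only the multiplicity of the first curve is prescribed. Choose the later multiplicities one at a time, ending with the framing on the non-compact orbit, so that every $Z_v(\mathbf k)$ is non-zero at $\tau$. For large $r$, the theta series is dominated at $\tau$ by the term $\mathbf k'=\mathbf k$. Hence $Z_U(\mathbf k)$ is holomorphic at $\tau$.
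\end{proof}

\section{Euler characteristics for cyclic covers in conic bundles}\label{sec:conic}

\subsection{Conic bundles}\label{sub:conic}
Let $P$ be the toric surface whose fan is the cone over an interval divided into unit segments. Let $T$ act on $P$ so that $H^0(\mathcal O_P)$ is positively graded, and let $\kappa$ be the weight of the symplectic form.

Let $C_i=(g_i=0)$, $1\le i\le N$, be distinct smooth irreducible invariant curves, including all the compact curves. Assume that any two of them meet in at most one point, and that $(*)$ holds there for suitable local equations. Put $m_{ij}=C_i\cdot C_j$ for $i\ne j$.

Let $\mathcal N$ be an equivariant line bundle with $\mathcal N^{n}\cong\mathcal O(\sum r_iC_i)$, where $0\le r_i\le n$. Let $\pi\colon X\to P$ be the resolution (\ref{small}) of $st=\prod g_i$, with $t$ taking values in $\mathcal N$. Let $S\subset X$ be the strict transform of
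\[
t^n=g_1^{r_1}\cdots g_N^{r_N}.
\]
We assume that $(X,S)$ is a model, and that $\mu_n\subset T$ acts trivially on $P$ and faithfully on $t$. Over the general point of $C_i$, the surface $S$ has the form $t^{n-r_i}=s^{r_i}$. Since $S\setminus\Gamma$ is smooth,
\begin{align}\label{smooth}
r_i\in\{0,1,n-1,n\}\quad\text{if $C_i$ is not compact.}
\end{align}

Put $H_i=D_i-\frac{r_i}n\pi^*C_i$. Then $\sum H_i=0$ and $S=\sum(n-r_i)D_i$ as equivariant classes. Every $L\in\Pic(X)_\Q$ has the form $\sum\lambda_iH_i+\pi^*L_P$.

\begin{thm}\label{conic}
If $\lambda$ is generic, then $(X,S,L)$ is modular.
\end{thm}

The proof occupies the rest of this section. The part of a framing that does not lie over the $C_i$ is pulled back from $P$, and we absorb it into $L_P$.

\subsection{The product formula}
For $F\in\mathcal M$, the $\mu_n$-invariant part of $\pi_*F(l)$ is a fractional ideal on $P$. Its reflexive hull has the form $\mathcal O(\sum\nu_i(l_i)C_i)$. Here $\nu_i\colon\Z\to\Z$ has increments $0$ or $1$, and $\nu_i(k+n)=\nu_i(k)+r_i$. The function $\nu_i$ is fixed by the framing if $C_i$ is not compact. It is otherwise arbitrary.

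Split $\Theta_i=\Z-\lambda_i$ into $\Theta_i^+$ and $\Theta_i^-$. The set $\Theta_i^+$ consists of the points at which $\nu_i(\lfloor\lambda_i+\theta\rfloor)$ jumps, so it is a union of $r_i$ classes modulo $n$. For $n$-periodic subsets $A\subset\Theta_i$ and $A'\subset\Theta_j$ put
\[
\langle A,A'\rangle=\prod\Phi_{m_{ij}}(q^{\theta'-\theta}),\qquad m_{ii}:=\infty .
\]
The product runs over the pairs $\theta<\theta'$ in $A\times A'$, modulo simultaneous translation by $n$.

Fix $\nu$. The remaining choices of $F$ are local over the points $o\in P^T$. At such a point we apply Subsection~\ref{sub:wall} to the curves through $o$. By $T$-localization, we may count only the $\mu_n$-invariant $\lambda$-chains. Such a chain is determined by its invariant parts
\[
\mathfrak a(\theta)\cdot\mathcal O\Bigl(\sum\nu_i(\lfloor\lambda_i+\theta\rfloor)C_i\Bigr).
\]
The ideals $\mathfrak a(\theta)$ form a cyclic chain in the sense of the appendix. Let $I^\nu$ be the chain in which all $\mathfrak a(\theta)$ are trivial. Then
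\[
(\gamma_I-\gamma_{I^\nu})(\lambda)=\int_0^n\length(O/\mathfrak a(\theta))\,d\theta .
\]
By Proposition~\ref{trace}, the series of chains at $o$, normalized by $I^\nu$, is
\[
\prod_{k\ge1}(1-q^{nk})^{-1}\prod_{i,j}\langle\Theta_i^+,\Theta_j^-\rangle .
\]
If no $C_i$ passes through $o$, then $S\to P$ is \'etale there, and the same expression counts the sheaves directly.

We have $\rho_{ij}=r_j-r_i$. So the factor in Proposition~\ref{wall} for $i<j$ equals
\[
\frac{\langle\Theta_j^+,\Theta_i\rangle}{\langle\Theta_j,\Theta_i^+\rangle}=\frac{\langle\Theta_j^+,\Theta_i^-\rangle}{\langle\Theta_j^-,\Theta_i^+\rangle}.
\]
Divide by these factors, and integrate over the configurations of points in $P^T$. Since $\chi(P^T)=\chi(P)$ and $\chi(C_i^T)=\chi(C_i)$, the sheaves of type $\nu$ contribute
\begin{align}\label{product}
q^{h(\nu)}\prod_{k\ge1}(1-q^{nk})^{-\chi(P)}\prod_i\langle\Theta_i^+,\Theta_i^-\rangle^{\chi(C_i)}\prod_{i<j}\langle\Theta_i^+,\Theta_j^-\rangle\langle\Theta_j^-,\Theta_i^+\rangle
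\end{align}
to $Z(S,L,1)$. Here $h(\nu)=h_L(F)+\sum_o(\gamma_{I^\nu}-\gamma_F)(\lambda)$ for any $F$ of type $\nu$.

\subsection{The exponent}
Write $\nu_i(k)-r_ik/n=\bar\nu_i+\delta_i(k)$, where $\delta_i$ is periodic with mean zero. Put
\[
M_\nu=L_P+\frac\kappa2+\sum\bar\nu_iC_i,\qquad
b_{ij}=\frac n2\sum_{\theta\in\Theta_i^+/n\Z}\ \sum_{\theta'\in\Theta_j^-/n\Z}B\Bigl(\frac{\theta-\theta'}n\Bigr).
\]

\begin{lem}\label{exponent}
If $L$ is balanced, then $M_\nu$ is a rational combination of the compact curves, and
\[
h(\nu)=-\frac n2M_\nu^2-\frac{n\chi(P)}{24}+\sum_{i<j}m_{ij}b_{ij}-\frac12\sum_i\chi(C_i)b_{ii}.
\]
\end{lem}
\begin{proof}
Put $s_{ij}=r_i(n-r_j)/n$. We have $\pi_*(SH_i)=0$, and $D_iD_j'=0$ for $i<j$. Hence $\int_SH_iH_j=m_{ij}s_{ij}$ for $i<j$. Since $\sum H_i=0$,
\begin{align}\label{quad}
\frac12\int_S\Bigl(\sum\lambda_iH_i\Bigr)^2=-\frac12\sum_{i<j}m_{ij}s_{ij}(\lambda_i-\lambda_j)^2 .
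\end{align}

The number $h(\nu)$ is given by (\ref{h}), with $\psi_2$ corrected by an affine function of $\lambda$. At a vertex $l\in V(\lambda)$, the corrected coefficients are those of $I^\nu_l$, which is a sum of $n$ line bundles on $P$. Riemann--Roch on $P$ gives $\psi_1=n\int_PM_\nu$ and
\[
\psi_2(l)=\frac n2\int_PM_\nu^2-\frac n{24}\int_P(\kappa^2-2c_2(P))+\frac12\sum_{k\in\Z/n}\int_P\Bigl(\sum_i\delta_i(l_i+k)C_i\Bigr)^2 .
\]
The kernel of $\int_P$ on $H^2_T(P,\Q)$ is spanned by the compact curves. This proves the first assertion.

The step function $d_i(\theta)=\delta_i(\lfloor\lambda_i+\theta\rfloor)$ has mean zero. It jumps by $1-r_i/n$ on $\Theta_i^+$ and by $-r_i/n$ on $\Theta_i^-$. Expand it in sawtooth functions, and use $\sum_{k\in\Z/n}B((x+k)/n)=B(x)/n$. This gives
\[
\int_0^nd_id_j\,d\theta=-b_{ij}+\frac{s_{ij}}2B(\lambda_i-\lambda_j)\qquad(i\le j).
\]
The average of $\lfloor\lambda+\theta\one\rfloor$ over $0\le\theta<1$ is $\lambda$. The variance of the difference of its $i$-th and $j$-th coordinates is $\frac16-B(\lambda_i-\lambda_j)$. Since $\psi_2$ has quadratic part (\ref{quad}), we obtain
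\begin{align*}
\psi_2(\lambda)={}&\frac n2M_\nu^2-\frac n{24}\int_P(\kappa^2-2c_2(P))\\
&+\sum_{i<j}m_{ij}\Bigl(\frac{s_{ij}}{12}-b_{ij}\Bigr)+\frac12\sum_i\Bigl(\frac{s_{ii}}{12}-b_{ii}\Bigr)\int_PC_i^2 .
\end{align*}

The presentation (\ref{small}) gives $c_2(X)=\pi^*c_2(P)+\sum D_iD_i'$. Therefore
\[
\int_Sc_2(X)=n\chi(P)+2\sum_{i<j}m_{ij}s_{ij}+\sum_is_{ii}\int_PC_i^2,\qquad
\int_SS=\sum_ir_i(n-r_i)\int_PC_i .
\]
Substitute these into (\ref{h}), and use the adjunction formula $\int_PC_i^2=\kappa\int_PC_i-\chi(C_i)$. We get the stated expression plus
\[
\kappa\sum_i\Bigl(\frac{b_{ii}}2+\frac{r_i(n-r_i)}{24}\Bigr)\int_PC_i .
\]
If $C_i$ is compact, the integral vanishes. Otherwise the bracket vanishes by (\ref{smooth}). Indeed, $b_{ii}=0$ when $r_i\in\{0,n\}$, and $b_{ii}=-(n-1)/12$ when $r_i\in\{1,n-1\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{conic}}
\begin{proof}
Put
\[
\Psi_{ij}=q^{m_{ij}b_{ij}}\langle\Theta_i^+,\Theta_j^-\rangle\langle\Theta_j^-,\Theta_i^+\rangle\quad(i<j),\qquad
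\Psi_i=q^{-b_{ii}/2}\langle\Theta_i^+,\Theta_i^-\rangle .
\]
By (\ref{product}) and Lemma~\ref{exponent},
\begin{align}\label{final}
Z(S,L,1)=\eta(q^n)^{-\chi(P)}\sum_\nu q^{-nM_\nu^2/2}\prod_i\Psi_i^{\chi(C_i)}\prod_{i<j}\Psi_{ij}.
\end{align}

Each $\Psi_{ij}$ is a product of units (\ref{siegel}) in the variable $q^n$. In $\Psi_i$, the pairs with $\theta'-\theta\equiv k$ modulo $n$ are as numerous as those with $\theta'-\theta\equiv-k$. So $\Psi_i$ is a product of inverse Siegel functions and of a power of $\eta(q^n)/\eta(q^{n/2})$, which comes from $k=n/2$. It is therefore a modular unit.

There are finitely many choices of the sets $\Theta_i^+$. Once they are fixed, $\nu$ is determined up to adding an integer to $\nu_i$ for each compact $C_i$. So $M_\nu$ runs over a coset of a negative definite lattice of rank $\chi(P)-1$. Hence (\ref{final}) is modular of weight $-1/2$.

Finally we insert a character $\zeta$. For fixed $\nu$, the cycle $D(F)$ varies only along curves contracted by $\pi$. This variation is recorded by the linear parts of the functions $\gamma_F$. Our identities hold for all $\lambda$ in an alcove, so they keep track of these linear parts. The effect of $\zeta$ is thus to multiply each $q^{|\theta'-\theta|}$ in $\Psi_{ij}$ by $\xi_{ij}^{\sgn(\theta'-\theta)}$, for a root of unity $\xi_{ij}$. It also multiplies the whole term by a root of unity depending on $\nu$. Adding $1$ to $\nu_i$ is the twist by $\pi^*C_i$, so this last factor is a constant times a character of the lattice. The series remains modular.
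\end{proof}

\section{Proof of the main result}\label{sec:proof}

Let $f$ be as in Theorem~\ref{main}, of degree $d$ for coprime weights $w_1,w_2,w_3$. Put $\kappa=w_1+w_2+w_3$. Suppose first that the quadratic part of $f$ has rank at least two. By the equivariant Morse lemma, $f=xy-z^k$ in homogeneous coordinates, and the theorem follows from (\ref{toda}). From now on we assume that the rank is at most one.

\subsection{The Newton polygon}
Let $\Lambda$ be the lattice of Laurent monomials of degree zero.

\begin{lem}\label{normal}
After a graded change of coordinates,
\[
f=m_0+m_1\prod_{j=1}^{\ell}(u-u_j).
\]
Here $m_0,m_1$ are non-zero multiples of monomials, $u$ and $m_0/m_1$ give a basis of $\Lambda$, $\ell\ge1$, and the $u_j\in\C^*$ are distinct.
\end{lem}
\begin{proof}
The first Betti number of the link is twice the genus of $(S_f\setminus0)/T$. This genus is the number of monomials of degree $d-\kappa$~\cite{Dol}. So no monomial of degree $d$ is divisible by $xyz$. Hence every lattice point of the Newton polygon lies on a coordinate plane.

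The polygon is not a segment. Otherwise $f$, being irreducible, would be a binomial, and an isolated binomial singularity is of type $A$. The polygon has no interior lattice point. So it either has width one or is twice a unimodular triangle~\cite{Rab}. Note also that an edge containing three lattice points lies on a coordinate plane.

Suppose that the polygon is twice a unimodular triangle. Then $f$ is a quadratic form in $x^a,y^b,z^c$ with $a,b,c$ pairwise coprime. Since $f$ is not exceptional, we may assume $a=1$. A substitution $x\mapsto x+\gamma y^b$ removes the monomial $y^{2b}$, and the new polygon has width one.

So assume width one. If the polygon is a unimodular triangle, we are done. Otherwise it has an edge containing three lattice points, or it is a unit parallelogram. In the latter case two of its four vertices lie on the same coordinate plane. In both cases the polygon has height one over an edge contained in a coordinate plane. So we may write $f=f_0(x,y)+z^cf_1(x,y)$.

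Since the singularity is isolated, $f_1$ is constant or has a linear term. After a graded change of $x,y$ we may assume that $f_1$ is a constant or $x$. The rank assumption gives $c\ge2$. Then $f_0$ is square free, again because the singularity is isolated. Take $u$ to be a generator of the degree zero monomials in $x,y$.
\end{proof}

\subsection{Toric models}
We regard Laurent monomials as affine functions on the plane
\[
\mathbb A=\{v\in\R^3:v_1+v_2+v_3=1\}.
\]
The triangle $\Delta$ with vertices $e_1,e_2,e_3$ corresponds to $\C^3$. The point $p=(w_1,w_2,w_3)/\kappa$ lies in its interior. Let $\varphi$ be the minimum of the monomials of $f$. Its corner locus consists of three rays from $p$, which we call \emph{legs}. They divide $\mathbb A$ into three convex \emph{sectors}. Each leg lies on a line $\sigma=0$, where $\sigma\in\Lambda$ is the primitive vector along the corresponding edge of the Newton triangle.

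\begin{lem}\label{legs}
At most one leg crosses the interior of a given side of $\Delta$. For such a leg, the edge of the Newton triangle is primitive. Moreover, for a suitable choice of the sign of $\sigma$, we have $\sigma(e)=-1$ at an endpoint $e$ of that side.
\end{lem}
\begin{proof}
Suppose that $\varphi$ is not linear on $[e_1,e_2]$. Then $S_f$ contains the $z$-axis, and it is smooth at the general point of this axis. Up to exchanging $x$ and $y$, the Newton boundary of $f$ over $\C(z)$ is therefore the segment joining two monomials $xz^c$ and $y^bz^{c'}$. Take $\sigma=y^bz^{c'}/xz^c$ and $e=e_1$.
\end{proof}

Every other leg passes through a vertex $e$ of $\Delta$. In both cases, we call the ray from $e$ parallel to the leg its \emph{companion}.

By Lemma~\ref{legs}, the function $u$ takes one of the values $0,\pm1$ at a lattice point. Replace $u$ by $u^{-1}$ if necessary. We can then choose integral coordinates $(\mathsf x,\mathsf y)$ on $\mathbb A$ in which
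\begin{align}\label{cases}
u=\mathsf y,\qquad\text{or}\qquad u=k\mathsf y-1\ \text{ with }k\ge2\text{ and }\ell=1 .
\end{align}
We may also assume that $m_0/m_1$ is $n\mathsf x$ plus a function of $\mathsf y$, with $n\ge1$. One leg is horizontal and points to the right. The other two form a broken line, which crosses height $j$ at a point with $\mathsf x=\xi_j$. For $j\in\Z$ we have $\xi_j\in\frac1n\Z$.

Choose a large lattice rectangle $\Pi$ containing $\Delta$ in its interior. We require the non-horizontal legs to leave $\Pi$ through its top and bottom, and all three companions to leave $\Pi$ at lattice points.

Each regular unimodular triangulation of $\Pi$ defines a smooth quasi-projective toric Calabi--Yau 3-fold $X$. Let $S\subset X$ be the closure of the part of $S_f$ in the torus. Since $p$ is interior to $\Pi$, the ring $H^0(\mathcal O_X)$ is positively graded. The open set $S\setminus\Gamma$ does not depend on the triangulation. The orbit of a cell meets $S$ only if the relative interior of the cell meets a leg.

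Call a triangle \emph{good} if its interior meets no leg, or if it meets exactly one leg, this leg is as in Lemma~\ref{legs}, and $\sigma\ge-1$ on the triangle.

\begin{lem}\label{good}
Let $\Pi_0$ be a union of triangles which contains $p$ in its interior and meets each leg in an interval. Let $U\subset X$ be the corresponding open set. If all other triangles are good, then $S$ is smooth at the non-fixed points outside $U$, and $U$ satisfies the conditions for a core.
\end{lem}
\begin{proof}
Suppose that $\varphi$ is linear on a cell. On the orbit of this cell, the local equation of $S$ restricts to a monomial or to an edge polynomial. The edge polynomials are square free by Lemma~\ref{normal}. So $S$ is smooth along this orbit.

Now take a triangle outside $\Pi_0$ that is crossed by a leg. In its chart, the two monomials of that leg become $x,\,y^bz^c$ or $xy,\,z^k$, because $\sigma\ge-1$. Every other monomial of the local equation is at least the minimum of these two on the triangle. It is therefore divisible by one of them. So $S$ is smooth or of the form $xy=z^k$ at the fixed point. The orbit of a crossed edge is a single $T$-orbit with this point in its closure, so $S$ is smooth along it.

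The limit as $t\to0$ takes the orbit of a cell to the orbit of the next cell in the direction of $p$. So $S\cap U$ is closed under these limits. The closure of the set of limits of general points of $S$ is a fixed component, and it lies in $U$. General points have no limit as $t\to\infty$. A non-hyperbolic fixed point outside $U$ would contradict one of these two facts.
\end{proof}

\begin{lem}\label{first}
There is a regular unimodular triangulation containing $\Delta$ for which $(X,S)$ is a model with core $\C^3$. In particular, every regular unimodular triangulation of $\Pi$ gives a model.
\end{lem}
\begin{proof}
We first show that $\varphi(v)\le0$ at every lattice point $v$. If two coordinates of $v$ are non-positive, use a monomial of $f$ that does not involve the third variable. Otherwise we may assume $v_2,v_3>0$, and then $v_1\le-\max(v_2,v_3)$. Since the singularity is isolated, $f$ contains $x^a$, $x^ay$ or $x^az$ with $a\ge1$, and we use that monomial.

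The function $\varphi$ vanishes at the vertices of $\Delta$. So $\Delta$ lies in a cell of the subdivision defined by the heights $-\varphi$. Perturb these heights first by the distance to $\Delta$, and then by a generic strictly convex function. This refines the subdivision to a regular unimodular triangulation containing $\Delta$.

For each sector, the convex hull $K$ of its lattice points in $\Pi$ is a face of the subdivision. Each companion lies, within $\Pi$, in such a face. So a leg through a vertex of $\Delta$ is a union of edges outside $\Delta$.

Let $\Delta'\ne\Delta$ be a triangle whose interior meets a leg. Then its interior is disjoint from $\Delta$ and from every $K$. Each sector contains a vertex of $\Delta$, by Lemma~\ref{legs}, and it also contains a corner of $\Pi$. So $\Delta\cup K$ separates the two legs of that sector, and the interior of $\Delta'$ meets only one leg. A segment from this leg, outside $\Delta$, to the line $\sigma=-1$ must meet either $\Delta$ or the companion. Hence $\sigma\ge-1$ on $\Delta'$. Now apply Lemma~\ref{good}.
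\end{proof}

\begin{lem}\label{second}
There is a regular unimodular triangulation of $\Pi$ whose model has a core in common with a model as in Subsection~\ref{sub:conic}.
\end{lem}
\begin{proof}
Put $k_j=\lfloor\xi_j\rfloor$. Let $\Pi_0$ be the union of the parallelograms spanned by consecutive segments $[k_j,k_j+1]\times\{j\}$. For $R\gg0$, a generic perturbation of the heights $R\mathsf y^2+(\mathsf x-k_{\mathsf y})^2$ gives a regular unimodular triangulation. In it, $\Pi_0$ and all horizontal lattice lines are unions of cells.

We check that $p$ is interior to $\Pi_0$. In the first case of (\ref{cases}), $p=(\xi_0,0)$ and $\xi_0\notin\Z$. In the second case, $p$ lies at distance $(1-1/k)/n$ to the right of the chord from $(\xi_0,0)$ to $(\xi_1,1)$. This chord is at distance at least $1/n$ from the right side of its parallelogram. So $p$ is interior in both cases, and $\Pi_0$ contains the broken line.

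The horizontal leg either runs along edges, or it lies in the strip $0\le\mathsf y\le1$, where $u\ge-1$. By Lemma~\ref{good}, the open set $U$ defined by $\Pi_0$ is a core.

Let $P$ be the toric surface given by the projection to $\mathsf y$. It has one toric curve $C_j$ for each integral height. Let $t$ be the monomial $\mathsf x$, viewed as a section of $\mathcal N=\mathcal O(-\sum k_jC_j)$. Then $U\to P$ is the conic bundle (\ref{small}) for the curves $C_j$, ordered according to the diagonals of the parallelograms.

Let $G_1,\dots,G_\ell\subset P$ be the closures of the curves $u=u_i$. In the first case of (\ref{cases}), they are disjoint affine lines transverse to $C_0$. In the second case, $G_1$ is the smooth curve $u_1\alpha=\beta^{k-1}$ in the chart with coordinates $\alpha=1-\mathsf y$ and $\beta=\mathsf y$. So $(*)$ holds. The equation $f=0$ takes the form $t^n=\prod g_i^{r_i}$, with exponent $n(\xi_j-k_j)$ along $C_j$ and exponent $1$ along each $G_i$. The group $\mu_n$ which scales $t$ and fixes $P$ acts trivially on $u$ and on $m_0/m_1$. These generate $\Lambda$, so $\mu_n\subset T$.

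Form the conic bundle $X''$ for all the curves $G_i$ and $C_j$, placing the $G_i$ first. Let $S''\subset X''$ be the strict transform. Then $U$ is the complement in $X''$ of the divisors $D_i$ over the $G_i$. Near such a divisor, the equation of $S''$ expresses the coordinate $b_i$ in terms of the others, so $S''$ is smooth there. Hence $(X'',S'')$ is a model. The last paragraph of the proof of Lemma~\ref{good} shows that $U$ is a core of it.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
\begin{proof}
The heights for which every lattice point of $\Pi$ is a vertex form a convex cone. A generic segment in this cone connects the triangulations of Lemmas~\ref{first} and~\ref{second} through regular unimodular triangulations. Consecutive ones differ by the flip of a parallelogram~\cite[Chapter~7]{GKZ}, that is, by the flop of a $(-1,-1)$-curve.

Choose a rational class $L$ on the toric models, and one on $X''$ with the same restriction to $U$. We choose them generically. Then $L$ has non-integral degree on all flopped curves, and Theorem~\ref{conic} applies to $X''$.

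So $(X'',S'',L)$ is modular. By Proposition~\ref{core}, used twice, the toric model of Lemma~\ref{second} is modular. By Proposition~\ref{flop}, so is the model of Lemma~\ref{first}. By Proposition~\ref{core} again, so is its core $(\C^3,S_f)$.

Every rank one reflexive sheaf $E$ on $S_f$ is the sheaf of an invariant Weil divisor, which we take as the framing. The set $\mathcal M$ then consists of the graded submodules of finite colength in $E$. By $T$-localization, its series is $\sum_m\chi(\Quot^m(E))q^{m+h(E)}$. For $E=\mathcal O_{S_f}$, the exponent is given by (\ref{mu}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Stratify $\Hilb^m(S)$ by the lengths at the singular points. The series is the product of (\ref{got}) for the smooth locus and of the $l$ punctual series. By $T$-localization, the latter are the series of Theorem~\ref{main}. The total weight is $-(\chi(S)-l)/2-l/2$.
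\end{proof}

\section{Appendix: Combinatorics on cyclic chains of ideals}

Let $O$, $o$ and $g_i$ be as in Subsection~\ref{sub:wall}. Let $\Theta_i^\pm\subset\R$ be pairwise disjoint, discrete and $n$-periodic. We call their elements \emph{steps}. All ideals below have quotient supported at $o$, and $|\mathfrak a|$ denotes the colength.

A \emph{cyclic chain} is an $n$-periodic family of ideals $\mathfrak a(\theta)$, constant between steps. Its values $\mathfrak a$ before and $\mathfrak a'$ after a step are required to satisfy
\[
g_i\mathfrak a\subset\mathfrak a'\subset\mathfrak a\quad\text{on }\Theta_i^+,\qquad
g_i\mathfrak a'\subset\mathfrak a\subset\mathfrak a'\quad\text{on }\Theta_i^- .
\]

\begin{prop}\label{trace}
With the notation of Section~\ref{sec:conic},
\[
\int_{\text{cyclic chains}}q^{\int_0^n|\mathfrak a(\theta)|d\theta}\,d\chi=\prod_{k\ge1}(1-q^{nk})^{-1}\prod_{i,j}\langle\Theta_i^+,\Theta_j^-\rangle .
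\]
\end{prop}
\begin{proof}
We may assume that $0$ is not a step. Read the steps in $(0,n)$ as a word. Give a chain the weight $Q^{|\mathfrak a(0)|}\prod x_\theta^{d_\theta}$, where $d_\theta\ge0$ is the length of the step $\theta$. We work with formal power series in these variables. The required series is the specialization $Q=q^n$, with $x_\theta=q^{\mp\theta}$ for a step of sign $\pm$.

Suppose that a positive step $\theta$ of index $i$ is followed by a negative step $\theta'$ of index $j$. Fix the ideals $\mathfrak a$ before and $\mathfrak b$ after the pair. The middle ideal $\mathfrak c$, and the middle ideal $\mathfrak c'$ for the reversed order, satisfy
\[
g_i\mathfrak a+g_j\mathfrak b\subset\mathfrak c\subset\mathfrak a\cap\mathfrak b,\qquad
\mathfrak a+\mathfrak b\subset\mathfrak c'\subset g_j^{-1}\mathfrak a\cap g_i^{-1}\mathfrak b .
\]
The choices $\mathfrak c=\mathfrak a\cap\mathfrak b$ and $\mathfrak c'=\mathfrak a+\mathfrak b$ have the same weight. Each further unit of length contributes $x_\theta x_{\theta'}$.

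If $i\ne j$, the Koszul complex of $(g_i,g_j)$ gives
\[
|g_i\mathfrak a+g_j\mathfrak b|+|g_j^{-1}\mathfrak a\cap g_i^{-1}\mathfrak b|=|\mathfrak a|+|\mathfrak b|+m_{ij}.
\]
So Lemma~\ref{exchange} applies to $J=\mathfrak a$ and $J'=g_i^{-1}\mathfrak b$, with $\rho=1$ and the two indices exchanged.

If $i=j$, then $(\mathfrak a\cap\mathfrak b)/g_i(\mathfrak a+\mathfrak b)$ is, at $o$, a module of rank one over a discrete valuation ring. The ideals $\mathfrak c$ correspond to its submodules of finite colength, and the ideals $\mathfrak c'$ to its submodules of finite length. Decomposing it into cyclic modules shows that the two series differ by $\Phi_\infty$.

In both cases, the series of the word is $\Phi_{m_{ij}}(x_\theta x_{\theta'})$ times the series of the word with the two steps exchanged.

Use these exchanges to bring all negative steps to the front. Then move the base point of the cycle past them. This puts them at the end of the word and multiplies each of their variables by $Q$. After specialization, it replaces $\theta'$ by $\theta'+n$. Repeating the procedure produces each factor of $\prod\langle\Theta_i^+,\Theta_j^-\rangle$ exactly once. In the $Q$-adic limit, only the constant chains remain. They contribute $\prod_k(1-Q^k)^{-1}$ by (\ref{got}).
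\end{proof}

\begin{exam}
Take a single curve, $n=5$, $\Theta^+=\{0,1\}+5\Z$ and $\Theta^-=\{2,3,4\}+5\Z$. The cyclic chains are the $\mu_5$-invariant ideals on the product of a line with the cusp $t^3=s^2$. Proposition~\ref{trace} gives
\[
\prod_{k\ge1}\frac1{(1-q^k)(1-q^{5k-2})(1-q^{5k-3})}=1+q+3q^2+5q^3+\cdots .
\]
This is the Rogers--Ramanujan product known from cylindric partitions~\cite{FW}. Products of this kind are the factors $\Psi_i$ in (\ref{final}). They come from the singular curves that the flops create on $S$.
\end{exam}

\end{document}
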